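\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\sc Uniqueness and Symmetry of Canham Minimizers\\ with Small Isoperimetric Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract:}
The Canham problem asks for the closed surface of genus $g$ with the least Willmore energy at a given isoperimetric ratio $v$. Yu and Chen conjectured that in genus $0$, and in genus $1$ below the ratio of the Clifford torus, the solution is unique and is a surface of revolution. We prove this for all sufficiently small $v$. We also prove uniqueness for small $v$ in genus $2,3,4,5$ and $11$. There the solution has exactly the symmetries of the equilateral triangle, tetrahedron, triangular bipyramid, octahedron and icosahedron, respectively. In every genus, a solution with small $v$ is determined by the positions of its $g+1$ necks and inherits all their symmetries. No symmetry is imposed on the competing surfaces.

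\section{Uniqueness problem for deflated vesicles}\label{sec:intro}
Once the area, volume and topology of a vesicle are fixed, does bending elasticity leave it any choice of shape? In Canham's model \cite{Canham} a vesicle is a closed embedded surface $\Sigma\subset\R^3$ of genus $g$ that solves
\begin{equation}\label{eq:canham}
\min_\Sigma\ W(\Sigma):=\int_\Sigma H^2\quad\text{subject to}\quad \frac{6\sqrt\pi\,V(\Sigma)}{A(\Sigma)^{3/2}}=v .
\end{equation}
Here $H$ is the mean of the principal curvatures, $A$ is the area and $V$ is the enclosed volume. We call a solution a \emph{minimizer} and denote its energy by $\beta_g(v)$. For every $g$ and every $v\in(0,1)$ a smooth minimizer exists, and $\beta_g(v)<8\pi$. This is the combined result of \cite{Schygulla,KMR,MS,Scharrer,KM}. Uniqueness is always meant up to homothety, that is, up to dilations and Euclidean isometries.

\subsection{Genus $0$ and $1$}
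Yu and Chen \cite[Conjecture 1.1]{YC} conjectured that for $g=0,1$ the minimizer is unique, and that it is
\begin{itemize}
\item[(i)] a surface of revolution if $g=0$;
\item[(ii)] a surface of revolution if $g=1$ and $v\le\frac32(2\pi^2)^{-1/4}$;
\item[(iii)] a M\"obius image of the Clifford torus if $g=1$ and $v\ge\frac32(2\pi^2)^{-1/4}$.
\end{itemize}
In case (iii) the minimizers are known explicitly from the Marques--Neves theorem \cite{MN}. Yu and Chen reduced this case to a monotonicity statement, which was then proved in \cite{MM} and \cite{BY}.

In cases (i) and (ii) no explicit solution is available. For $g=0$ and $v\to0$, Schygulla \cite{Schygulla} proved convergence to a double sphere, and Kuwert and Li \cite{KL} found the catenoidal neck that joins the two sheets. Metsch \cite{Metsch} obtained the same picture within the class of surfaces of revolution. These results do not decide whether the minimizer, the \emph{stomatocyte} of the physics literature \cite{SBL}, is unique or symmetric.

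\subsection{Higher genus}
For $g\ge2$, M\"obius invariance of $W$ is a source of non-uniqueness \cite[Section 1.1]{YC}. For small $v$, vesicles made of two concentric membranes joined by necks have been studied in the laboratory \cite{MBF} and in simulations \cite{Noguchi}. Scharrer, Schlierf and West \cite{SSW} proved that, as $v\to0$, minimizers degenerate into two spheres and $g+1$ catenoids. Scharrer \cite{Scharrer} asked where the necks are located. Kusner and McGrath \cite{KM} asked whether minimizers with small $v$ have any particular symmetries.

\subsection{This paper}
\begin{theorem}\label{thm:main}
Let $g\in\{0,1,2,3,4,5,11\}$. There is $v_g>0$ such that, for $0<v<v_g$, problem \eqref{eq:canham} has exactly one solution up to homothety. Its symmetry group is the subgroup of $O(3)$ that preserves the following subset of $\Sp$:
\begin{center}\small
\begin{tabular}{c|ccccccc}
$g$&0&1&2&3&4&5&11\\ \hline
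&one&antipodal&equatorial&regular&triangular&regular&regular\\
&point&pair&equilateral triangle&tetrahedron&bipyramid&octahedron&icosahedron
\end{tabular}
\end{center}
In particular, cases {\rm(i)} and {\rm(ii)} of the Yu--Chen conjecture hold for all small $v$.
\end{theorem}

This follows from a result valid in every genus. Put $N=g+1$. A \emph{Fekete configuration} is a minimizer of
$$\cI(p)=\sum_{i\ne j}\log\frac2{|p_i-p_j|},\qquad p=(p_1,\dots,p_N)\in(\Sp)^N .$$
It is \emph{nondegenerate} if the kernel of the Hessian of $\cI$ consists of infinitesimal rotations. Two configurations are \emph{congruent} if they differ by an element of $O(3)$ and a relabelling.

\begin{theorem}\label{thm:general}
Fix $g\ge0$. For all sufficiently small $v$ the following hold.
\begin{itemize}
\item[(a)] Every minimizer $\Sigma$ consists of two nearly concentric spheres joined by $N$ necks. The centres of the necks, defined precisely in Section~\ref{sec:III}, form a configuration $p(\Sigma)\in(\Sp)^N$. Its distance from the set of Fekete configurations tends to $0$ as $v\to0$.
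\item[(b)] Two minimizers with congruent neck configurations are homothetic. The symmetry group of $\Sigma$ is that of $p(\Sigma)$.
\item[(c)] Let $p^*$ be a nondegenerate Fekete configuration. Up to homothety, at most one minimizer has its neck configuration in a small fixed neighbourhood of $p^*$. The symmetry group of such a minimizer is conjugate to that of $p^*$.
\end{itemize}
\end{theorem}

Part (a) is asymptotic and serves as preparation. Parts (b) and (c) are exact statements at fixed $v>0$. The proof has four steps.
\begin{itemize}
\item[I.] Describe qualitatively how minimizers degenerate (Section~\ref{sec:I}).
\item[II.] For a class of \emph{admissible} surfaces, write $W$ as a function of finitely many variables, plus a positive quadratic form, plus a small error (Section~\ref{sec:II}).
\item[III.] Prove that every minimizer is admissible (Section~\ref{sec:III}).
\item[IV.] Join two minimizers by a path of admissible surfaces and derive a contradiction (Section~\ref{sec:IV}).
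\end{itemize}
The positions of the necks affect $W$ only at order $v^2/\log^2v$. The error in Step II is smaller than this by a \emph{power} of $v$. That margin allows Step IV to obtain all derivative estimates by interpolation.

The Green's function description of the sheets and its matching to catenoids come from Kapouleas's linearized doubling \cite{Kap}. Kusner and McGrath \cite{KM} used it to build comparison surfaces for \eqref{eq:canham}. A Coulomb-type interaction between the necks of minimal doublings appears in the work of Chu and Stern \cite{CS}.

\medskip\noindent{\bf Conventions.}
The normal $\nu$ points outward, the mean curvature vector is $H\nu$, and $\II$ is the second fundamental form. We put
$$h=\sqrt2\,v/3,\qquad L=\log(1/h).$$
We argue along sequences with $h\to0$, suppress the index, and pass to subsequences freely. The symbol $O^*(\varepsilon)$ denotes a quantity bounded by $h^{-o(1)}\varepsilon$. The Gagliardo--Nirenberg inequalities, used with derivatives of arbitrarily high order, give the following principle.
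\begin{itemize}
\item[(I)] Let $\varphi$ be defined on a ball of radius $h^{o(1)}$ or on a surface of bounded geometry, and let $\kappa\ge0$. Suppose that $\varphi=O^*(h^\kappa)$ in $L^2$ or in $L^\infty$, and that $D^j\varphi=O^*(h^{-2})$ for every $j$. Then $D^j\varphi=O^*(h^\kappa)$ pointwise for every $j\ge0$.
\end{itemize}

\section{Step I: Two spheres and $N$ catenoids}\label{sec:I}
A minimizer satisfies, for some $\lambda\in\R$,
\begin{equation}\label{eq:EL}
\Delta H+|\II^\circ|^2H=\lambda\Big(1+\frac{3V}{A}H\Big).
\end{equation}
The next proposition is essentially contained in \cite{Schygulla,KL,SSW}. We derive it in the form that we need.

\begin{proposition}\label{prop:bubbles}
Let $\Sigma$ be minimizers of area $8\pi$ with $v\to0$. Then $\lambda$ is bounded. After a translation there are points $q_1,\dots,q_N$ and scales $a_i\to0$, with $|q_i-q_j|\gg a_i+a_j$ for $i\ne j$, such that the following hold with $\rho(X)=\min_i(a_i+|X-q_i|)$.
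\begin{itemize}
\item[(a)] $\Sigma$ converges to $\Sp$ with multiplicity two: as varifolds, in Hausdorff distance, and smoothly away from the limits of the $q_i$. Its area in any ball of radius $r\to0$ is at most $(2+o(1))\pi r^2$. Moreover $\rho^{j+1}|\nabla^j\II|\le C_j$.
\item[(b)] $(\Sigma-q_i)/a_i$ converges smoothly to a catenoid whose waist is a unit circle centred at $0$.
\item[(c)] If $a_i\ll r\ll1$, then $(\Sigma-q_i)/r$ converges to a plane through $0$ with multiplicity two, smoothly away from the limits of the points $(q_j-q_i)/r$.
\item[(d)] The $N$ waist curves cut $\Sigma$ into two pieces $\Sigma_+$ and $\Sigma_-$, which contain the outer and the inner sheet.
\item[(e)] The integral of $|\II|^2$ over $\{\rho\le1/R\}\setminus\bigcup_iB(q_i,Ra_i)$ tends to $0$ as $h\to0$ and then $R\to\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
By Gauss--Bonnet, $\int|\II|^2<16\pi+8\pi N$. By Simon's diameter bound and monotonicity formula \cite{Simon}, $\Sigma$ converges as varifolds and in Hausdorff distance to an integral varifold of mass $8\pi$ and energy at most $8\pi$. Since $V\to0$, the limit has even multiplicity \cite{White}. Half of it is an integral varifold of energy at most $4\pi$, hence a round sphere; see \cite[Theorem 1.1]{SSW} and the comment after it. No energy is lost in the limit, so $\int H^2$ over shrinking balls tends to $0$. The monotonicity formula now gives the area bound in (a).

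Test \eqref{eq:EL} with the vector field $(|X|-1)X$. The variations of $W$, $V$ and $A$ are $O(1)$, $(1+o(1))V$ and $o(1)$, so $\lambda V$ is bounded. On any scale where the coefficients of \eqref{eq:EL} are bounded, a bound on $\II$ gives bounds on all its derivatives, by elliptic regularity for $H$ and for the local graph functions. By the usual point selection, smallness of $\int|\II|^2$ then gives a pointwise bound on $\II$. Suppose $|\lambda|\to\infty$. Rescale by $|\lambda|^{1/3}$ about points near which the curvature integral on this scale tends to $0$. The limit is flat and satisfies $\Delta H+|\II^\circ|^2H=\pm1$, which is absurd. So $\lambda$ is bounded.

Choose the pairs $(q_i,a_i)$ inductively, starting from $\rho=1$. If $\max\rho|\II|\to\infty$, rescale at a maximum point. The limit is a complete, embedded, non-flat minimal surface of finite total curvature with area ratios at most $2$. By Schoen's theorem \cite{Schoen} it is a catenoid, with multiplicity one, and we add it to the list. Each catenoid uses $8\pi$ of $\int|\II|^2$, so the process stops after some number $n$ of steps. This proves (a) and (b) with $n$ in place of $N$.

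A limit as in (c) is stationary and has area ratios at most $2$. By (b) and monotonicity it has density $2$ at the origin, so it is a cone. It is smooth and embedded outside a finite set, so it is a double plane.

Group the $q_i$ into clusters according to their mutual distances. By (a) and (c), the part of $\Sigma$ outside the balls $B(q_i,Ra_i)$ splits into boundedly many pieces of two kinds. A piece of the first kind converges, after rescaling, to a double sphere or double plane with discs removed. A piece of the second kind lies in a shell about some $q_i$ and meets each concentric sphere transversally in two circles. So this part of $\Sigma$ is a double cover of a sphere with $n$ holes. Therefore $2-2g=2(2-n)$, that is, $n=N$. Capping its $2N$ boundary circles gives a closed surface of Euler characteristic $4$, which must be disconnected. This proves (d). Finally, the double sphere and the catenoids account for $16\pi+8\pi N$ of $\int|\II|^2$, and (e) follows.
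\end{proof}

\section{Step II: Reduction to finitely many variables}\label{sec:II}
Write $X=e^tx$ with $x\in\Sp$, and give $\R^3\setminus\{0\}$ the conformal metric $dt^2+g_{\Sp}$. From now on $H$, $\nu$ and the geometry of $\Sigma$ refer to this metric, unless we say otherwise. The functionals $W,A,V$ keep their Euclidean meaning. With $\nu_t=\langle\nu,\partial_t\rangle$ we have
$$|\nabla t|^2=1-\nu_t^2,\qquad \Delta_\Sigma t=2H\nu_t,\qquad V=\tfrac13\int_\Sigma e^{3t}\nu_t,\qquad W=\int_\Sigma(H^2+\nu_t^2).$$
The last formula is conformal invariance, since $\nu_t^2$ is the ambient curvature of the tangent plane. If $\Sigma$ is cut into pieces $\Sigma_\pm$ and $\sigma=\pm1$ on $\Sigma_\pm$, it can be rewritten as
\begin{equation}\label{eq:identity}
W=\int_\Sigma H^2-\frac12\int_\Sigma|\nabla t|^2+\int_\Sigma\sigma\nu_t+\frac12\int_\Sigma(1-\sigma\nu_t)^2 .
\end{equation}

\subsection{Admissible surfaces}
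Consider parameters $P=(p_i,a_i,z_i)_{i=1}^N$ with $p_i\in\Sp$ and
\begin{equation}\label{eq:P}
a_i=h^{1+o(1)},\qquad z_i=O^*(h),\qquad |p_i-p_j|=h^{o(1)}\quad(i\neq j).
\end{equation}
Choose $d=h^{o(1)}$ with $10d\le\min(1,|p_i-p_j|)$. Let $(r,\theta)$ be geodesic polar coordinates about $p_i$, and let $e_\theta\in T_{p_i}\Sp$ be the unit vector in direction $\theta$. Let $U$ be $\Sp$ without the $N$ discs $\{r<a_i\}$. Fix a cutoff function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The reference surface $M_P$ is the union of the two graphs over $U$ given by
$$t=\chi(r/d)\big(z_i\pm a_i\arccosh(r/a_i)\big)\ \text{ near }p_i,\qquad t=0\ \text{ elsewhere}.$$
It is a smooth immersed surface of genus $g$ with $H=O^*(h)$. We orient it so that $\nu_t>0$ on the upper sheet. On the $i$th neck we use coordinates $(s,\theta)$, with $r=a_i\cosh s$ and $t=z_i+a_is$.

On $M_P$ put $\rho=(\sum_i|x-p_i|^{-2})^{-1/2}$. The metric of $M_P$ divided by $\rho^2$ has bounded geometry and area $O(L)$. Let $\|\zeta\|_j$ be the $C^j$ norm of $\zeta/\rho$ in this metric. Let $\Sigma(P,\zeta)$ be the normal graph of $\zeta$ over $M_P$. We call it \emph{admissible} if
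$$\|\zeta\|_j=O^*(h)\text{ for every }j,\quad\text{and its isoperimetric ratio is }v.$$
This notion does not depend on the choice of $d$. We regard functions on $\Sigma(P,\zeta)$ as functions on $M_P$. An admissible surface has $\rho H=O^*(h)$, and on the necks
\begin{equation}\label{eq:Jacobi}
2H=r^{-2}\big(\zeta_{ss}+\zeta_{\theta\theta}+2\sech^2\!s\,\zeta\big)+O^*(h).
\end{equation}

\subsection{Flux relations}
Let $G(x,p)=\log|x-p|+c_0$, with $c_0$ chosen to make the mean zero, so that $\Delta G=2\pi\delta_p-\frac12$. Put
$$G_i=G(\cdot,p_i),\qquad \ell_i=\log(a_i/2)+c_0,\qquad S=\sum_i a_i,\qquad \Delta^{-1}\varphi=\frac1{2\pi}\int_{\Sp} G(\cdot,x)\varphi(x)\,dx.$$
Integrals without a domain are over $\Sp$ in this section, and a bar denotes the mean.

Let $\Sigma$ be admissible. Let $f_\pm$ be $\pm2H$ on the upper and lower sheet, viewed as functions on $U$ and extended by zero. Put
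$$f_\pm=f_e\pm f,\qquad \phi_\pm=\Delta^{-1}f_\pm .$$
Let $\vartheta=(1-a_i^2/r^2)^{-1/2}$ for $a_i<r\le d$, and $\vartheta=1$ elsewhere. The area element of each sheet is $(1+O^*(h))\vartheta\,dx$.

Let $r_0=h^{1/2}$, and let $U_0$ be $\Sp$ without the discs $\{r<r_0\}$. Over $U_0$ the surface consists of two graphs $t=w_\pm$. Put $k_\pm=\frac1{4\pi}\int_{U_0}w_\pm$.

\begin{lemma}\label{lem:flux}
Up to errors $O^*(h^{3/2})$,
\begin{gather}
k_+-k_-=2h,\qquad \bar f_\pm=\mp S/2,\label{eq:flux0}\\
k_\pm+\phi_\pm(p_i)\pm\Big(a_i\ell_i+\sum_{j\ne i}a_jG_j(p_i)\Big)=z_i,\label{eq:flux1}\\
\frac1{2\pi}\int_U f\,\nabla_pG(\cdot,p_i)\,\vartheta+\sum_{j\ne i}a_j\nabla G_j(p_i)=0.\label{eq:flux2}
\end{gather}
\end{lemma}
\begin{proof}
We have $A=8\pi+O^*(h)$ and $V=4\pi(k_+-k_-)+O^*(h^2)$. This gives the first relation.

On $U_0$ we have $|\nabla w_\pm|+\rho|\nabla^2w_\pm|=O^*(h/\rho)$, so the mean curvature equation reads
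$$\Delta w_\pm=f_\pm+O^*(h^3/\rho^4).$$
For $r$ comparable to $r_0$,
$$w_\pm=z_i\pm a_i\log(2r/a_i)\pm\zeta+O^*(h^2),$$
and the error in the gradient is $O^*(h^{3/2})$. If $|\psi|+|\nabla\psi|+\rho|\Delta\psi|=O^*(1)$, Green's formula on $U_0$ therefore gives
\begin{equation}\label{eq:green}
\int_{U_0}w_\pm\Delta\psi=\int f_\pm\psi\pm2\pi\sum_ia_i\psi(p_i)+O^*(h^{3/2}).
\end{equation}
Taking $\psi=1$ gives the second relation in \eqref{eq:flux0}.

Next apply Green's formula with $\psi=G_i$. The expression $\int_{U_0}(G_i\Delta w_\pm-w_\pm\Delta G_i)$ equals $2\pi(\phi_\pm(p_i)+k_\pm)$. The circle about $p_i$ contributes $2\pi(z_i\mp a_i\ell_i)$, and the circle about $p_j$ contributes $\mp2\pi a_jG_j(p_i)$. This is \eqref{eq:flux1}.

Finally take $\psi=e\cdot\nabla_pG(\cdot,p_i)=-\frac12\cot(r/2)\,e\cdot e_\theta$, for a unit vector $e\in T_{p_i}\Sp$. This function is harmonic away from $p_i$. Green's formula gives
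$$\int_{U_0}2f\psi=Z-4\pi\sum_{j\ne i}a_j\psi(p_j)+O^*(h^{3/2}),\qquad Z=\sum_\pm\int_{r=r_0}(e\cdot e_\theta)\Big(\zeta_r+\frac\zeta r\Big)d\theta,$$
where $Z$ is summed over the two sheets. Now multiply \eqref{eq:Jacobi} by the Jacobi field $\sech s\,e\cdot e_\theta=-a_i\psi\,(1+O(r^2))$, and integrate over the part $r\le r_0$ of the $i$th neck. After division by $-a_i$,
$$\int_{a_i<r<r_0}2f\psi\,\vartheta=-Z+O^*(h^{3/2}).$$
Adding the two formulas gives \eqref{eq:flux2}.
\end{proof}

\subsection{The reduced energy}
Let $\varphi^\perp$ be the part of $\varphi\in L^2(\Sp)$ orthogonal to the affine functions. Define $\xi\in\R^3$ by
$$f=\bar f-2\,\xi\cdot x+f^\perp .$$
Then $\xi=O^*(h)$. Consider the quadratic form
$$Q(\varphi)=\int\varphi^2\vartheta+2\int\varphi\,\Delta^{-1}\varphi .$$
Since $\vartheta\ge1$ and the eigenvalue of $-\Delta$ after $2$ is $6$, we have
\begin{equation}\label{eq:Qpos}
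Q(\varphi)\ge\tfrac23\int\varphi^2\vartheta\qquad\text{if }\varphi=\varphi^\perp .
\end{equation}
Define
$$E(p,a)=-4\pi hS-2\pi\sum_ia_i^2\ell_i-2\pi\sum_{i\ne j}a_ia_jG_j(p_i)+\frac\pi2S^2-\pi\sum_ia_i^2 .$$
With $T_i=\xi\cdot x+\sum_{j\ne i}a_jG_j$, define $Y=(b_i,b_i')_{i=1}^N$ by
$$b_i=-h-a_i\ell_i-T_i(p_i),\qquad b_i'=-\nabla T_i(p_i).$$

For the remaining definitions suppose that the $p_i$ stay a fixed distance apart. The Green's function of $\Delta(\Delta+2)$ on the complement of the affine functions is
$$\Gamma(x,p)=\frac1{8\pi}|x-p|^2\log|x-p|+c+c'\,x\cdot p ,$$
and $(\Delta+2)\Gamma(\cdot,p)-\frac1{2\pi}G(\cdot,p)$ is affine. For $y=(y_j,y_j')_{j=1}^N$, with $y_j\in\R$ and $y_j'\in T_{p_j}\Sp$, put
$$\Phi_y=\sum_j(y_j+y_j'\cdot\nabla_p)\Gamma(\cdot,p_j).$$
Define a linear map $\cG$ by the expansion at $p_i$,
\begin{equation}\label{eq:Gdef}
\Phi_y=(\cG y)_i+\Big[(\cG y)_i'-\frac{y_i'}{4\pi}\Big(\log\frac{2r}{a_i}-\frac12\Big)\Big]\cdot re_\theta+O(|y|\,r^2|\log r|).
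\end{equation}
The map $\cG$ is symmetric. Its block in the unprimed variables is $\Gamma_p=(\Gamma(p_i,p_j))$. This matrix is positive definite, because the point masses $\delta_{p_i}$ are linearly independent modulo smooth functions. The block in the primed variables is $\operatorname{diag}\frac1{4\pi}\log(1/a_i)$ plus a smooth function of $p$. The off-diagonal blocks are smooth functions of $p$. So $\cG$ is positive definite for small $h$, with bounded inverse. Put
$$\cE(p,a,\xi)=E(p,a)+\tfrac12\,Y\cdot\cG^{-1}Y .$$
With $y=\cG^{-1}Y$, let $F$ be $\Delta\Phi_y$ on $U$, extended by zero.

\begin{proposition}\label{prop:expansion}
Every admissible surface satisfies $W\ge8\pi+E(p,a)-O^*(h^{5/2})$. If the $p_i$ stay apart, then
\begin{equation}\label{eq:expansion}
W=8\pi+\cE(p,a,\xi)+\tfrac12Q(f^\perp-F^\perp)+\tfrac12Q(f_e^\perp)+O^*(h^{5/2}).
\end{equation}
\end{proposition}
\begin{proof}
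We evaluate the four terms of \eqref{eq:identity} up to $O^*(h^{5/2})$, cutting along the circles $s=0$. The first term is $\frac14\sum_\pm\int f_\pm^2\vartheta$. The third is the area of the projections of the two halves, which is $8\pi-2\pi\sum a_i^2$. The fourth has its value on the exact catenoids,
$$\sum_i\frac{a_i^2}2\iint(1-\tanh|s|)^2\cosh^2\!s\,ds\,d\theta=\pi\sum_ia_i^2 .$$
For the second term, note that $f_\pm=O^*(h/\rho)$ implies $|\phi_\pm|+|\nabla\phi_\pm|=O^*(h)$. So \eqref{eq:green} applies to $\psi=\phi_\pm/h$. Since $f_\pm=\Delta\phi_\pm+\bar f_\pm$,
$$-\int_\Sigma|\nabla t|^2=\int_\Sigma t\,\Delta_\Sigma t=\sum_\pm\int_{U_0}w_\pm f_\pm=\sum_\pm\Big(\int f_\pm\phi_\pm\pm2\pi\sum_ia_i\phi_\pm(p_i)\mp2\pi k_\pm S\Big).$$
Altogether, with $\phi=\Delta^{-1}f$,
$$W=8\pi-\pi\sum a_i^2-2\pi hS+2\pi\sum a_i\phi(p_i)+\tfrac12Q(f)+\tfrac12Q(f_e).$$
The difference of the two equations \eqref{eq:flux1} gives $\phi(p_i)=-h-a_i\ell_i-\sum_{j\ne i}a_jG_j(p_i)+O^*(h^{3/2})$. Replacing $\vartheta$ by $1$ in the terms of $Q$ that involve an affine part costs $O^*(h^3)$, and linear functions then contribute nothing. So \eqref{eq:flux0} gives $Q(f)=\pi S^2+Q(f^\perp)$ and $Q(f_e)=Q(f_e^\perp)$. Hence
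\begin{equation}\label{eq:first}
W=8\pi+E+\tfrac12Q(f^\perp)+\tfrac12Q(f_e^\perp)+O^*(h^{5/2}).
\end{equation}
With \eqref{eq:Qpos} this proves the first claim.

Now let the $p_i$ stay apart, and define
$$\cL\varphi=\Big(\Delta^{-1}\varphi(p_i),\ \frac1{2\pi}\int_U\varphi\,\nabla_pG(\cdot,p_i)\,\vartheta\Big)_{i=1}^N .$$
By Lemma~\ref{lem:flux}, $\cL f^\perp=Y+O^*(h^{3/2})$. We need two facts about $F$. Note that $y=O^*(h)$. The part of $\Delta\Phi_y$ lost in the holes has $L^1$ norm $O^*(h^2)$. So $F-F^\perp$ and $\Delta^{-1}F-\Phi_y$ are $O^*(h^2)$ in $L^2$.

First, $(\Delta+2)\Phi_y$ equals $\frac1{2\pi}\sum_j(y_j+y_j'\cdot\nabla_p)G(\cdot,p_j)$ up to an affine function. Hence, for $\varphi=\varphi^\perp$,
$$Q(F^\perp,\varphi)=y\cdot\cL\varphi+O^*(h^2)\,Q(\varphi)^{1/2}.$$

Second, $\cL F^\perp=\cG y+O^*(h^{3/2})$. For the unprimed components this is immediate from \eqref{eq:Gdef}. For the primed components, split the integral at $r=r_0$. By Green's formula and \eqref{eq:Gdef}, the outer part is
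$$\frac1{2\pi}\int_{r=r_0} e_\theta\Big(\partial_r\Phi_y+\frac{\Phi_y}r\Big)d\theta=(\cG y)_i'-\frac{y_i'}{4\pi}\log\frac{2r_0}{a_i}.$$
In the inner part $F=-y_i'\cdot e_\theta/(2\pi r)+O^*(h)$, which contributes $\frac{y_i'}{4\pi}\arccosh(r_0/a_i)$. The logarithms cancel.

The two facts give
$$Q(f^\perp)-Q(f^\perp-F^\perp)=2Q(F^\perp,f^\perp)-Q(F^\perp)=y\cdot Y+O^*(h^{5/2}).$$
Inserting this in \eqref{eq:first} proves \eqref{eq:expansion}.
\end{proof}

\begin{proposition}\label{prop:test}
Let the $p_i$ stay apart, $a_i=h^{1+o(1)}$ and $\xi=O^*(h)$. There is an admissible surface with $W=8\pi+\cE(p,a,\xi)+O^*(h^{5/2})$.
\end{proposition}
\begin{proof}
Take $z_i=0$ and $y=\cG^{-1}Y$. Over $U_0$ use the graphs $t=\pm w$, where
$$w=h+\xi\cdot x+\sum_ja_jG_j+\Phi_y .$$
By \eqref{eq:Gdef} and the equation $\cG y=Y$, for $r$ comparable to $r_0$ we have
$$w=a_i\log\frac{2r}{a_i}-\frac r{4\pi}\Big(\log\frac{2r}{a_i}-\frac12\Big)\,y_i'\cdot e_\theta+O^*(h^2).$$
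On the $i$th neck, for $r\le r_0/2$, use
$$\zeta=-\frac{a_i}{2\pi}\Psi(s)\,y_i'\cdot e_\theta,\qquad \Psi=\tfrac12s\sinh s+\tfrac14s^2\sech s-\tfrac14\cosh s .$$
One checks that $\Psi''-\Psi+2\sech^2\!s\,\Psi=\cosh s$. So by \eqref{eq:Jacobi}, $2H=-y_i'\cdot e_\theta/(2\pi r)+O^*(h)$ there. Also $a_i\Psi=\frac r2(\log\frac{2r}{a_i}-\frac12)+O^*(h^2/r)$. Thus the two pieces agree on $r_0/2\le r\le r_0$ up to $O^*(h^2)$, with the corresponding scale-invariant bounds on derivatives. Join them by a cutoff function. The isoperimetric ratio of the result is $v+O^*(h^2)$. We make it exactly $v$ by a deformation of size $O^*(h^2)$ away from the necks.

For this surface, $f_e$ and $f-(-S/2-2\xi\cdot x+F)$ are $O^*(h^{3/2})$ in $L^2(\vartheta\,dx)$. Indeed, the error is $O^*(h)$ on the discs $r\le r_0$, which have area $O(h)$, and it is $O^*(h^3/\rho^4+h^2)$ on $U_0$. Now apply \eqref{eq:expansion}.
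\end{proof}

\subsection{Minimizing the reduced energy}
Let $\alpha$ be the small solution of $\alpha\log(1/\alpha)=h$, and put $\Lambda=\log(1/\alpha)$. Then $\Lambda\sim L$ and $\alpha\sim h/L$. Write
$$a_i=\alpha(1+\tau_i),\qquad \xi=\alpha\sqrt\Lambda\,\hat\xi,\qquad b_i=\alpha\hat b_i,\qquad \bu=(p,\hat\xi,\hat b).$$

\begin{lemma}\label{lem:reduced}
Assume \eqref{eq:P}. If $E\le\alpha^2(C-2\pi N\Lambda)$, then the $p_i$ stay apart and $\tau=O(\Lambda^{-1/2})$. If $\cE$ satisfies the same bound, then $\hat\xi$ and $\hat b$ are also bounded. On such sets $\bu$ serves as a smooth coordinate in place of $(p,a,\xi)$, and
\begin{equation}\label{eq:limit}
\alpha^{-2}\cE+2\pi N\Lambda\ \longrightarrow\ 2\pi\,\cI(p)+2\pi N|\hat\xi|^2+\tfrac12\,\hat b\cdot\Gamma_p^{-1}\hat b+\mathrm{const}\qquad\text{locally in }C^2 .
\end{equation}
\end{lemma}
\begin{proof}
Substitution gives, for a fixed quadratic polynomial $Q_0$,
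$$\frac E{2\pi\alpha^2}+N\Lambda=\sum_i\Big[\Lambda\tau_i^2-(1+\tau_i)^2\log(1+\tau_i)\Big]+\sum_{i\ne j}(1+\tau_i)(1+\tau_j)\log\frac2{|p_i-p_j|}+Q_0(\tau).$$
The second sum is nonnegative, and $\log(1+\tau_i)=o(\Lambda)$ by \eqref{eq:P}. So the right side is at least $\frac12\Lambda|\tau|^2-C$ plus the second sum. This proves the first claim. Next,
$$\hat b_i=\Lambda\tau_i-\sqrt\Lambda\,\hat\xi\cdot p_i+O(1),\qquad b_i'/\alpha=-\sqrt\Lambda\,\hat\xi^{(i)}+O(1),$$
where $\hat\xi^{(i)}$ is the projection of $\hat\xi$ to $T_{p_i}\Sp$. The $O(1)$ terms are fixed smooth functions of $(p,\tau)$. After its primed rows and columns are divided by $\sqrt\Lambda$, the matrix $\cG$ converges to $\operatorname{diag}(\Gamma_p,\frac1{4\pi}I)$. So a bound on $\cE$ bounds $\hat b$ and $\hat\xi^{(i)}$, and then also $\hat\xi\cdot p_i$.

By the implicit function theorem, $\tau$ is a function of $\bu$ and $\sqrt\Lambda\,\tau_i\to\hat\xi\cdot p_i$ in $C^2$. Hence $E$ contributes $2\pi\cI+2\pi\sum(\hat\xi\cdot p_i)^2+\mathrm{const}$ to the limit. The term $\frac12Y\cdot\cG^{-1}Y$ contributes $\frac12\hat b\cdot\Gamma_p^{-1}\hat b+2\pi\sum|\hat\xi^{(i)}|^2$. Their sum is \eqref{eq:limit}.
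\end{proof}

For bounded $\bu$, the surfaces of Proposition~\ref{prop:test} have $W<8\pi$. They are therefore embedded \cite{LY} and compete in \eqref{eq:canham}. Since $O^*(h^{5/2})=o(\alpha^2)$, the last three results give the following.

\begin{corollary}\label{cor:near}
We have $\beta_g(v)\le8\pi-(2\pi N-o(1))h^2/L$. If admissible surfaces satisfy $W\le\beta_g(v)+o(\alpha^2)$, then $p$ converges to a Fekete configuration and $\hat\xi,\hat b\to0$.
\end{corollary}

\section{Step III: Minimizers are admissible}\label{sec:III}
Let $\Sigma$ be minimizers as in Proposition~\ref{prop:bubbles}. By the inverse function theorem and varifold convergence, there is a unique small translation and dilation after which
\begin{equation}\label{eq:normal}
\int_\Sigma t=0,\qquad\int_\Sigma t\,x=0 .
\end{equation}
We call a surface satisfying \eqref{eq:normal} \emph{normalized}, and assume this from now on. Write $q_i=e^{z_i}p_i$.

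\begin{lemma}\label{lem:apriori}
We have $\|t\|_\infty+\|\nabla t\|_2+\|H\|_2\le Ch$ and $a_i^2=o(h^2/L)$.
\end{lemma}
\begin{proof}
Close $\Sigma_\pm$ by discs of area $O(a_i^2)$. The resulting cycles project to $\Sp$ with degree $\pm1$, so $\int\sigma\nu_t=8\pi+O(\sum a_i^2)$. By \eqref{eq:identity},
\begin{equation}\label{eq:lower}
0>W-8\pi\ge\int_\Sigma H^2-\frac12\int_\Sigma|\nabla t|^2-C\sum_ia_i^2 .
\end{equation}
A nonzero linear function has infinite Dirichlet integral on a catenoid. So Proposition~\ref{prop:bubbles}(b) gives
\begin{equation}\label{eq:asmall}
a_i^2=o(1)\int_{\Sigma\cap B(q_i,r)}|\nabla t|^2\qquad\text{whenever }r\gg a_i .
\end{equation}
Let $m=\|t\|_2$, which tends to $0$. From \eqref{eq:lower}, \eqref{eq:asmall} and $\|\nabla t\|_2^2\le2m\|H\|_2$ we get $\|H\|_2+\|\nabla t\|_2\le Cm$. As $\|H\|_2\to0$, the Michael--Simon inequality \cite{MiS} gives a uniform Sobolev inequality on $\Sigma$. Moser iteration and Caccioppoli's inequality then give, for every function $\varphi$ and every small $r$,
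\begin{equation}\label{eq:moser}
\|\varphi\|_\infty^2+\log\frac1r\int_{\Sigma\cap B(q_i,r)}|\nabla\varphi|^2\le C\big(\|\varphi\|_2^2+\|\Delta_\Sigma\varphi\|_2^2\big).
\end{equation}
For the second term one uses a logarithmic cutoff between the radii $r$ and $\sqrt r$.

Suppose $m/h\to\infty$. On the two sheets, $t/m$ converges to functions $u_\pm$, weakly in $W^{2,2}$ away from the limits of the $p_i$. By \eqref{eq:moser} the $u_\pm$ are bounded, so they extend to $W^{2,2}(\Sp)$. Also by \eqref{eq:moser}, neither the $L^2$ norm nor the Dirichlet integral concentrates. We have $u_+\ge u_-$ and $\int(u_+-u_-)\le\lim V/m=0$. So $u_+=u_-=u$, and $u\ne0$. By \eqref{eq:normal}, $u$ is orthogonal to the affine functions, so $\int(\Delta u)^2\ge6\int|\nabla u|^2$. But $|\Delta_\Sigma t|\le2|H|$ and \eqref{eq:lower} give $\int(\Delta u)^2\le2\int|\nabla u|^2$. This is a contradiction.

Hence $m\le Ch$, and \eqref{eq:moser} bounds $\|t\|_\infty$. By \eqref{eq:asmall}, $a_i=o(h)$. Then \eqref{eq:asmall} and \eqref{eq:moser} with $r=h$ give $a_i^2=o(h^2/L)$.
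\end{proof}

By Lemma~\ref{lem:apriori}, Proposition~\ref{prop:bubbles}(a) and (I),
\begin{equation}\label{eq:pointwise}
\rho H=O^*(h)\ \text{ on }\Sigma,\qquad |\nabla t|=O^*(h^{1/2})\ \text{ where }\rho\ge h^{1/2}.
\end{equation}
In particular $\Sigma_\pm$ are graphs over the points of $\Sp$ at distance at least $2h^{1/2}$ from all $p_i$.

\begin{lemma}\label{lem:sizes}
The parameters of $\Sigma$ satisfy \eqref{eq:P}.
\end{lemma}
\begin{proof}
Let $0<\mu_1\le\mu_2\le\cdots$ be the nonzero eigenvalues of $-\Delta_\Sigma$, with orthonormal eigenfunctions $\varphi_j$. We first show that
\begin{equation}\label{eq:mu2}
\mu_2\ge2-CL^{-2}.
\end{equation}
Assume $\mu_2\le2$. By \eqref{eq:moser}, $\varphi_1$ and $\varphi_2$ are bounded and have Dirichlet integral $O(1/L)$ in the balls $B(q_i,4h^{1/4})$. There are about $L$ dyadic radii $r$ in $[4h^{1/2},h^{1/4}]$. So we can choose one for which no distance $|p_i-p_j|$ lies in $[r/10,10r]$, and $\varphi_1,\varphi_2$ have Dirichlet integral $O(L^{-2})$ over the annuli of radii $r$ and $2r$ about the $p_i$.

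Remove from $\Sp$ one disc of radius $r$ for each cluster of the $p_i$. Choose a combination $\varphi$ of $1,\varphi_1,\varphi_2$ with $\|\varphi\|_2=1$ and with mean zero on each of the two graphs over the remaining domain. On each sheet, extend $\varphi$ boundedly into the discs, adding Dirichlet integral $O(L^{-2})$. The discs and the parts of $\Sigma$ over them have area $O(r^2)$. By \eqref{eq:pointwise}, the metric of the graphs is round up to $O^*(h)$. So the Poincar\'e inequality on $\Sp$ gives \eqref{eq:mu2}.

Put $t_j=\int t\varphi_j$. By \eqref{eq:lower}, \eqref{eq:mu2} and Lemma~\ref{lem:apriori},
$$8\pi-W\le\tfrac14\sum_j\mu_j(2-\mu_j)t_j^2+C\sum_i a_i^2\le\tfrac12\mu_1t_1^2+o(h^2/L).$$
Let $0\le\eta\le1$ vanish on the waist curves, tend to $1$ in $L^2$, and satisfy $\int|\nabla\eta|^2=O(1/L)$. Testing with $\sigma\eta$ gives $\mu_1\le(1+o(1))\int|\nabla\eta|^2/8\pi$. With \eqref{eq:mu2} it also gives $\varphi_1\to\pm\sigma/\sqrt{8\pi}$ in $L^2$. Since
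$$\int\sigma t=\int t\nu_t+o(h)=V+o(h)=8\pi h+o(h),$$
we have $t_1^2=(8\pi+o(1))h^2$. Comparison with Corollary~\ref{cor:near} shows that every such $\eta$ satisfies
\begin{equation}\label{eq:cap}
\int_\Sigma|\nabla\eta|^2\ge(4\pi N-o(1))/L .
\end{equation}

Let $\eta_i[r_1,r_2]$ be the logarithmic cutoff about $q_i$ that rises from $0$ at radius $r_1$ to $1$ at radius $r_2$. If $r_1\ll r_2\ll1$, Proposition~\ref{prop:bubbles}(a) bounds its Dirichlet integral by $(4\pi+o(1))/\log(r_2/r_1)$. Take $\eta=\min_i\eta_i[2a_i,1/L]$. Since $a_i\le h$, \eqref{eq:cap} forces $\log(1/a_i)\sim L$ for every $i$.

Suppose $|q_1-q_2|\le h^\epsilon$ for a fixed $\epsilon\in(0,1)$. Replace the first two cutoffs by the single function
$$\frac{1-\epsilon}{1+\epsilon}\min_{i=1,2}\eta_i[h,h^\epsilon]+\frac{2\epsilon}{1+\epsilon}\,\eta_1[2h^\epsilon,1/L].$$
Its Dirichlet integral is at most $(8\pi+o(1))/((1+\epsilon)L)$, which contradicts \eqref{eq:cap}. Finally, $z_i=O(h)$ by Lemma~\ref{lem:apriori}.
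\end{proof}

\begin{lemma}\label{lem:graph}
$\Sigma=\Sigma(P,\zeta)$ with $\|\zeta\|_j\to0$ for every $j$.
\end{lemma}
\begin{proof}
The point is to show that the necks are not tilted. The part of $\Sigma_\pm$ with $Ra_i\le|X-q_i|\le h^{1/3}$ is an annulus, by Proposition~\ref{prop:bubbles}(c) and Lemma~\ref{lem:sizes}. Its modulus is $O(L)$, by the length--area method in the metric $|dX|/|X-q_i|$. In conformal coordinates $(s,\theta)$, the Euclidean normal $n$ and Euclidean mean curvature $H_{\rm euc}$ satisfy
$$n_s=n\times n_\theta-2H_{\rm euc}X_s .$$
Let $\bar n(s)$ be the mean of $n$ over $\theta$. By Wirtinger's inequality, $|\int n\times n_\theta\,d\theta|\le\int|n_\theta|^2d\theta$. So the total variation of $\bar n$ is at most
$$C\int|\II|^2+C\sqrt L\,\|H_{\rm euc}\|_2,$$
with both integrals taken over the annulus. The first term is small for large $R$ by Proposition~\ref{prop:bubbles}(e). The second tends to $0$, because $|H_{\rm euc}|\le C(1+|H|)$ and the annulus has area $O(h^{2/3})$.

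For a large fixed $K$, each subannulus $r\le|X-q_i|\le Kr$ has large modulus, so it contains a coordinate circle. By Proposition~\ref{prop:bubbles}(c), $n$ has small oscillation on such a subannulus. Thus $n$ is nearly constant on the whole annulus. At the outer end $n\to\pm p_i$, by \eqref{eq:pointwise}.

It follows that the limit catenoid has axis $p_i$, and that $|\nabla t|\to0$ wherever $\rho\gg a_i$. Together with $|t|\le Ch$ and the curvature bounds of Proposition~\ref{prop:bubbles}(a), this proves the lemma.
\end{proof}

The translations and the dilation of the catenoid give the Jacobi fields
\begin{equation}\label{eq:fields}
\sech s\cos\theta,\qquad\sech s\sin\theta,\qquad\tanh s,\qquad1-s\tanh s .
\end{equation}
Call $\zeta$ \emph{centred} if, on each neck, it is orthogonal to these four functions in $L^2(\{|s|\le1\},ds\,d\theta)$. By the inverse function theorem, there is a unique change of $(p_i,a_i,z_i)$ of size $o(a_i)$ that makes $\zeta$ centred. The resulting points $p_i$ form the \emph{neck configuration} $p(\Sigma)$. This construction commutes with the action of $O(3)$.

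The next estimate is of a type familiar from gluing constructions.

\begin{lemma}\label{lem:linear}
Let $\|\zeta_0\|_j,\|\zeta_1\|_j\to0$ for every $j$, and let $\zeta_1-\zeta_0$ be centred. Let $H_0,H_1$ be the mean curvatures of $\Sigma(P,\zeta_0)$ and $\Sigma(P,\zeta_1)$. Then
$$\|\zeta_1-\zeta_0\|_0\le h^{-o(1)}\sup\rho\,|H_1-H_0| .$$
\end{lemma}
\begin{proof}
We have $2(H_1-H_0)=\cJ(\zeta_1-\zeta_0)$ for a linear operator $\cJ$. In scale-invariant norms, its coefficients differ by $o(1)$ from those of the Jacobi operator of $M_P$. Fix $\gamma\in(0,1)$. We claim that all centred $\zeta$ satisfy
$$\sup\rho^{-\gamma}|\zeta|\le C_\gamma\sup\rho^{2-\gamma}|\cJ\zeta| .$$
Otherwise, normalize the left side to be $1$ and rescale by $\rho$ at a point where the supremum is attained. There are two possible nonzero limits.

The first is a centred Jacobi field on the catenoid of growth $O(r^\gamma)$. By separation of variables it is a combination of the functions \eqref{eq:fields}, so it vanishes. The second is a harmonic function on the plane or the sphere with finitely many punctures, at least one. It is bounded by a multiple of the $\gamma$th power of the distance to the punctures. Its singularities are removable, it is constant by Liouville's theorem, and the constant is $0$. This proves the claim.

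Since $h^{1+o(1)}\le\rho\le C$, the lemma follows by letting $\gamma\to1$.
\end{proof}

Apply Lemma~\ref{lem:linear} to $\Sigma$ and $M_P$. By \eqref{eq:pointwise} we get $\|\zeta\|_0=O^*(h)$, and then $\|\zeta\|_j=O^*(h)$ by (I). So \emph{minimizers are admissible}. Corollary~\ref{cor:near} now proves Theorem~\ref{thm:general}(a).

\section{Step IV: Uniqueness and symmetry}\label{sec:IV}
Let $\Sigma_0=\Sigma(P_0,\zeta_0)$ be normalized minimizers, with $\zeta_0$ centred. The necks stay apart, so we fix $d>0$. We use a set $\cS\subset(\Sp)^N$ containing $p(\Sigma_0)$, of one of two kinds.
\begin{itemize}
\item[(A)] $\cS$ is the single configuration $p(\Sigma_0)$.
\item[(B)] $p(\Sigma_0)$ tends to a nondegenerate Fekete configuration $p^*$, and $\cS$ is a small fixed ball in the normal slice to the $O(3)$-orbit of $p^*$.
\end{itemize}
Use linear coordinates on $\cS$, and put
$$|P-P_0|=|p-p(\Sigma_0)|+h^{-1}\big(|a-a(\Sigma_0)|+|z-z(\Sigma_0)|\big).$$
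Derivatives in $P$ are taken in these units.

If $|P-P_0|\le L^{-2}$, then corresponding neck sizes have ratio tending to $1$, since $a_i\sim h/L$. In this case we identify $M_P$ with $M_{P_0}$ as follows. For $r\le d/2$ the identification preserves $(s,\theta)$, with the frame at $p_i$ moved by parallel transport. For $r\ge d$ it preserves $x$ and the sheet. In between we interpolate smoothly. The property of being centred is then independent of $P$. We use the weight $\rho$ of $M_{P_0}$ throughout and put
$$\dist\big(\Sigma(P,\zeta),\Sigma_0\big)=|P-P_0|+h^{-1}\|\zeta-\zeta_0\|_0 .$$
On a neck, a change of $p_i$ or $z_i$ is an isometry of the cylinder, and a change of $a_i$ is a dilation in normal coordinates. This has the following consequence.
\begin{itemize}
\item[(S)] The quantity $\rho H$, the two sides of \eqref{eq:EL} multiplied by $\rho^3$ (for fixed $\lambda$ and $V/A$), and the densities of $W,A,V$ and of the integrals \eqref{eq:normal} in the rescaled metric are smooth functions of $P$ and of a finite jet of $\zeta/\rho$. Their derivatives of each order are $O^*(1)$.
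\end{itemize}

\begin{lemma}\label{lem:stability}
Let $0<\kappa\le\frac14$. Let $\Sigma=\Sigma(P,\zeta)$ be admissible and normalized, with $\zeta$ centred and $p\in\cS$. If $W(\Sigma)\le\beta_g(v)+O^*(h^{2+2\kappa})$, then $\dist(\Sigma,\Sigma_0)=O^*(h^\kappa)$.
\end{lemma}
\begin{proof}
By \eqref{eq:limit}, $\alpha^{-2}\cE$ is uniformly convex on the product of $\cS$ with a small fixed ball in the variables $(\hat\xi,\hat b)$. Let $\bu^*$ be its minimum point there. By Corollary~\ref{cor:near}, the variables $\bu$ of $\Sigma$ lie in this set. By Proposition~\ref{prop:test}, $\beta_g(v)\le8\pi+\cE(\bu^*)+O^*(h^{5/2})$. So \eqref{eq:expansion} gives
\begin{equation}\label{eq:growth}
h^2|\bu-\bu^*|^2+Q(f^\perp-F^\perp)+Q(f_e^\perp)=O^*(h^{2+2\kappa}).
\end{equation}
By \eqref{eq:normal}, the integrals of $w_++w_-$ over $U_0$ against $1$ and $x$ are $O^*(h^2)$. By \eqref{eq:flux0} and \eqref{eq:green} with $\psi=x$, the affine part of $f_e$ is $O^*(h^{3/2})$. Hence $f_e=O^*(h^{1+\kappa})$ in $L^2(\vartheta\,dx)$. The sum of the two equations \eqref{eq:flux1} then gives $z_i=O^*(h^{1+\kappa})$.

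All of this applies to $\Sigma_0$ as well. Therefore $|P-P_0|=O^*(h^\kappa)$, and the identification of $M_P$ with $M_{P_0}$ is defined.

On the two sheets $2H=f\pm f_e$. By \eqref{eq:growth}, $2H$ is within $O^*(h^{1+\kappa})$ in $L^2(M_P)$ of the explicit function $-S/2-2\xi\cdot x+F$. Pulled back to $M_{P_0}$, this function depends on $\bu$ with derivative $O^*(h/\rho)$. So the mean curvatures of $\Sigma$ and $\Sigma_0$ differ by $O^*(h^{1+\kappa})$ in $L^2$. By (I), they differ pointwise by $O^*(h^{1+\kappa}/\rho)$.

For fixed $\zeta$, the quantity $\rho H$ of $\Sigma(P',\zeta)$ is $O^*(h)$ on the whole ball $|P'-P_0|\le L^{-2}$. By (S) and (I), its derivative in $P'$ is $O^*(h)$. So the mean curvatures of $\Sigma(P_0,\zeta)$ and $\Sigma(P_0,\zeta_0)$ also differ by $O^*(h^{1+\kappa}/\rho)$. Lemma~\ref{lem:linear} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:unique}
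Let $\Sigma_1=\Sigma(P_1,\zeta_1)$ be normalized minimizers with the same $v$ as $\Sigma_0$, with $\zeta_1$ centred and $p(\Sigma_1)\in\cS$. Then $\Sigma_1=\Sigma_0$ for small $h$.
\end{proposition}
\begin{proof}
Suppose that $\delta=\dist(\Sigma_1,\Sigma_0)>0$. By Lemma~\ref{lem:stability}, $\delta=O^*(h^{1/4})$.

\medskip\noindent
$1^\circ$ \emph{The difference is smooth relative to its own size.}
Subtract the equations \eqref{eq:EL} for $\Sigma_1$ and $\Sigma_0$. The first variation formulas show that their areas and volumes differ by $O^*(\delta)$. By (S), the function $(\zeta_1-\zeta_0)/\rho$ satisfies a linear, uniformly elliptic equation of fourth order in the rescaled metric. The coefficients are bounded in every $C^j$. The right side is $O^*(\delta+|\lambda_1-\lambda_0|)$ in every $C^j$, where $\lambda_0,\lambda_1$ are the two multipliers.

Integrate this equation against a fixed nonnegative bump function away from the necks, moving all derivatives onto the bump function. This gives $|\lambda_1-\lambda_0|=O^*(\delta)$. Interior Schauder estimates then give $\|\zeta_1-\zeta_0\|_j=O^*(\delta)$. Since $\|\zeta_1-\zeta_0\|_0\le h\delta$, we can apply (I) to $(\zeta_1-\zeta_0)/(\rho\delta)$ and obtain
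\begin{equation}\label{eq:diff}
\|\zeta_1-\zeta_0\|_j=O^*(h\delta)\qquad\text{for every }j.
\end{equation}

\noindent
$2^\circ$ \emph{A path through both minimizers.}
Choose five fixed bump functions $\psi_1,\dots,\psi_5$, supported away from the necks, so that the $5\times5$ matrix with columns $(\int\psi_l,\int\sigma\psi_l,\int\sigma\psi_l\,x)$ is invertible. Up to a constant factor in the first row and an error $o(1)$, it is the matrix of first variations of the isoperimetric ratio and the integrals \eqref{eq:normal}. For $|\omega|\le L^{-3}$ put
$$\Sigma^\omega=\Sigma\Big(P_0+\frac\omega\delta(P_1-P_0),\ \ \zeta_0+\frac\omega\delta(\zeta_1-\zeta_0)+\sum_lc_l(\omega)\psi_l\Big).$$
Without the last term, the five constraints are violated by $O^*(h)$. By (S), \eqref{eq:diff} and the implicit function theorem, there is a unique small $c(\omega)=O^*(h)$ for which $\Sigma^\omega$ is normalized and has isoperimetric ratio $v$. All its derivatives are $O^*(1)$, hence $O^*(h)$ by (I). Since $c(0)=c(\delta)=0$, we have $c(\omega)=O^*\big(h|\omega|(|\omega|+\delta)\big)$.

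Thus $\Sigma^\omega$ is admissible, its graph function is centred, and $\Sigma^0=\Sigma_0$, $\Sigma^\delta=\Sigma_1$. At $\omega=h^{1/8}$,
\begin{equation}\label{eq:far}
\dist(\Sigma^\omega,\Sigma_0)\ge\tfrac12h^{1/8}.
\end{equation}

\noindent
$3^\circ$ \emph{The energy along the path.}
Put $e(\omega)=h^{-2}\big(W(\Sigma^\omega)-\beta_g(v)\big)$. By \eqref{eq:first}, $e=O^*(1)$. By (S), its derivatives of each order are $O^*(h^{-2})$. By (I), they are all $O^*(1)$.

Both surfaces are minimizers, so $e(0)=e'(0)=e(\delta)=0$. Taylor's formula gives $e''(0)=O^*(\delta)$, and then
$$e(h^{1/8})=O^*(\delta h^{1/4}+h^{3/8})=O^*(h^{3/8}).$$
Lemma~\ref{lem:stability} with $\kappa=\frac3{16}$ now shows that $\dist(\Sigma^\omega,\Sigma_0)=O^*(h^{3/16})$ at $\omega=h^{1/8}$. This contradicts \eqref{eq:far}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Part (a) was proved in Section~\ref{sec:III}. If the first statement of (b) failed along a sequence $v\to0$, we could move the two minimizers so that their neck configurations agree. This contradicts Proposition~\ref{prop:unique} in case (A).

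A symmetry of a normalized minimizer $\Sigma$ fixes the origin, by uniqueness of the normalization, and it preserves $p(\Sigma)$. Conversely, if $O\in O(3)$ preserves $p(\Sigma)$, then $O\Sigma=\Sigma$ by Proposition~\ref{prop:unique}. This proves (b).

For (c), the orbit of $p^*$ is isolated among Fekete configurations. By (a), neck configurations near $p^*$ converge to this orbit, so they can be rotated into the slice $\cS$. Uniqueness is then Proposition~\ref{prop:unique} in case (B). The symmetry group of $p^*$ preserves $\cS$, after relabelling, so by uniqueness it preserves $\Sigma$. Conversely, by the slice theorem, every symmetry of $p(\Sigma)\in\cS$ is a symmetry of $p^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:general} it suffices to show that each listed configuration is the only Fekete configuration up to congruence, and that it is nondegenerate. For $N=1$ there is nothing to prove. Uniqueness is elementary for $N=2,3$. It is proved in \cite{DLT} for $N=5$, and it is part of \cite[Theorem 1.2]{CK} for $N=4,6,12$. To check nondegeneracy, write $\cI=\sum_{i<j}\varphi(p_i\cdot p_j)+\mathrm{const}$ with $\varphi(t)=-\log(1-t)$.

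Let $N=4,6,12$. Let $\tilde\varphi$ be the Hermite interpolant of $\varphi$ with double nodes at the inner products $p_i^*\cdot p_j^*$, $i\neq j$. The proof in \cite{CK} shows that $p^*$ also minimizes $\sum_{i<j}\tilde\varphi(p_i\cdot p_j)$. By the Hermite remainder formula, $\varphi-\tilde\varphi$ is nonnegative and vanishes to exactly second order at the nodes. So near $p^*$,
$$\cI(p)-\cI(p^*)\ge c\sum_{i<j}(p_i\cdot p_j-p_i^*\cdot p_j^*)^2 .$$
A null vector of the Hessian therefore preserves all edge lengths to first order. On each triangular face it agrees with an infinitesimal rotation, and adjacent faces give the same rotation.

Let $N=5$. Move the equatorial points $e_j$ by $\theta_j$ in longitude and $\eta_j$ in latitude, and move the poles by horizontal vectors $u$ and $u'$. After a rotation, $\sum\theta_j=0$. Let $Je_j$ be $e_j$ turned by a right angle in the equatorial plane. The quadratic part of $\cI$ is
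$$\sum_j\Big(\theta_j+\frac{u+u'}2\cdot Je_j\Big)^2+\sum_j\Big(\eta_j+\frac{u-u'}2\cdot e_j\Big)^2+\frac13\Big(\sum_j\eta_j\Big)^2+\frac14|u+u'|^2 .$$
It vanishes only on infinitesimal rotations. In the same notation, the quadratic part is $\sum\theta_j^2+\frac13(\sum\eta_j)^2$ for $N=3$ and $\frac14|u+u'|^2$ for $N=2$. These also vanish only on rotations.
\end{proof}

\section{Final Remarks}
The thresholds $v_g$ come from compactness arguments, and we have no numerical value for them. The theorem does not address the Yu--Chen conjecture at intermediate ratios. Uniqueness should not be expected at every such ratio, since the genus $0$ computations in \cite{SBL} show discontinuous changes of shape. Rotational symmetry for all ratios in cases (i) and (ii) remains open.

In any further genus, Theorem~\ref{thm:general} gives uniqueness and exact symmetry for small $v$ as soon as the Fekete configuration of $g+1$ points is known to be unique and nondegenerate. The minimizer for eight points was recently identified in \cite{KLT}, which makes genus $7$ the next case to check.

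\end{document}
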